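\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{mainthm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\supp}{\operatorname{supp}}
\newcommand{\mass}{\operatorname{mass}}
\newcommand{\load}{\operatorname{load}}
\newcommand{\atom}{\operatorname{at}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cV}{\mathcal V}
\newcommand{\E}{\mathbb E}
\newcommand{\pten}{\mathbin{\widehat\otimes}}

\begin{document}

\title[Amenability of groupoid $L^p$-operator algebras]{Amenability of $L^p$-operator algebras associated with locally compact groupoids}
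\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Johnson's theorem from groups to groupoids: a locally compact Hausdorff groupoid with a Haar system is amenable if and only if its $L^1$-convolution algebra is an amenable Banach algebra. In that case its reduced $L^p$-operator algebra is amenable for every $p\in[1,\infty]$, with a universal bound on the approximate diagonal. For an \'{e}tale groupoid and any fixed $p$, amenability of the groupoid is equivalent to amenability of each of the full $L^p$-operator algebra, the reduced $L^p$-operator algebra, and the $I$-norm completion. The proof lifts approximate identities like the pairing-valued ones of groupoid Morita theory to bounded families in a projective tensor product. As applications, we characterize amenable actions by amenability of their $L^p$ crossed products, and property~A by amenability of the $\ell^p$ uniform Roe algebra.
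\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A locally compact groupoid is amenable if its range fibers carry approximately invariant continuous families of probability measures \cite{Ren,ADR}. This notion includes amenability of groups, amenability of group actions, and property~A of metric spaces. A Banach algebra is amenable if all its bounded derivations into dual bimodules are inner. The second notion owes its name to Johnson's theorem \cite{Joh1}, according to which a locally compact group $\Gamma$ is amenable exactly when $L^1(\Gamma)$ is.

A groupoid $G$ with a Haar system $\{\lambda^x\}$ has several convolution Banach algebras. The direct analogue of the group algebra is the completion $L^1(G)$ of $C_c(G)$ in the norm $\sup_x\int|f|\,d\lambda^x$. There are also the $I$-norm completion $F_I(G)$ and the reduced $L^p$-operator algebras $F^p_{\red}(G)$. For \'{e}tale groupoids, these algebras and the full algebras $F^p(G)$ have been studied extensively; see \cite{GL,CGT,BKM,CDW}.

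The problem considered here is whether Johnson's theorem survives the passage to groupoids. We show that it does; see Theorems~\ref{thm:forward}, \ref{thm:L1} and~\ref{thm:link}, and Corollary~\ref{cor:etale}.

\begin{mainthm}
Let $G$ be a locally compact Hausdorff groupoid with a Haar system, and let $p\in[1,\infty]$.
\begin{enumerate}
\item $G$ is amenable if and only if the Banach algebra $L^1(G)$ is amenable.
\item If $G$ is amenable, then so is $F^p_{\red}(G)$.
\item If $G$ is \'{e}tale, then amenability of any one of $G$, $F_I(G)$, $F^p(G)$ and $F^p_{\red}(G)$ implies amenability of the other three.
\end{enumerate}
\end{mainthm}

No countability assumption is needed. We also prove the converse of (2) for second-countable groupoids that are equivalent to \'{e}tale groupoids.

For $p=2$, the assertions about groupoid $C^*$-algebras are known. They follow from the relation between amenability of $G$ and nuclearity \cite{ADR}, together with the theorem of Connes \cite{Con} and Haagerup \cite{Haa} that nuclear and amenable $C^*$-algebras are the same. Haagerup's proof uses the structure of injective von Neumann algebras and the noncommutative Grothendieck inequality, so it does not apply to the other completions.

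For $p\neq2$, the earlier positive results known to us come from amenable groups or matrix algebras inside the algebra. They include $\ell^1$ crossed products of commutative $C^*$-algebras by discrete amenable groups \cite{JEP}, the compact operators on $L^p$-spaces \cite{GJW}, and Phillips's spatial $L^p$ UHF algebras and $L^p$ Cuntz algebras \cite{Phi}. For amenable actions of possibly nonamenable groups, Monod \cite{Mon} and Brodzki, Niblo, Nowak and Wright \cite{BNNW} proved analogues of Johnson's characterization by bounded cohomology. The result closest to (1) is due to Awazu \cite{Awa}. It characterizes amenable actions of discrete groups on compact spaces by a weakened form of amenability for an associated Banach algebra. Our theorem uses Johnson's original notion. To our knowledge, for $p\ne 2$ it is new even for such actions.

The difficulty is already visible for \'{e}tale groupoids. An approximately invariant function $\xi$ suggests the formal diagonal $\sum_\gamma\xi(\gamma)\,\gamma\otimes\gamma^{-1}$. Amenability bounds the sums of $\xi$ over range fibers, but the natural estimate for the projective norm of this tensor also involves the sums over source fibers. For the usual choice of $\xi$ on the boundary of a free group, the latter grow exponentially. Outside the \'{e}tale case there is a further obstacle, since $G$ need not have enough local bisections to give the formula a meaning.

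Our construction parallels the key tool in the $L^p$ equivalence theorem of Chung, Delf\'{\i}n and Wang \cite{CDW}. Building on \cite{MRW,MW}, they construct approximate identities that are finite sums of pairings \cite[Proposition~4.8]{CDW}. These converge in the $I$-norm, and so work for all $p$ at once. Such a sum is the image under multiplication of a tensor $d=\sum_l\phi_l\otimes\psi_l$. Morita equivalence requires no bound on $d$. We show that $d$ can be chosen with universally bounded projective norm. Moreover, the insertion
\[
a\otimes b\longmapsto\sum_l(a*\phi_l)\otimes(\psi_l*b)
\]
can be made to convert finitely many prescribed $I$-norm estimates into projective norm estimates (Theorem~\ref{thm:factor}). Insertion commutes with the bimodule operations. It therefore turns the weak approximate diagonal supplied by amenability into a bounded one. For the converse we use the other ingredient of \cite{CDW}, the linking groupoid of \cite{SW}, to move an approximate diagonal to an \'{e}tale corner.

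\subsection*{Organization of the paper.}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:tensor} proves a tensor norm estimate, which is used in Section~\ref{sec:units} to construct the approximate identities. Approximate diagonals are built in Section~\ref{sec:forward}, and the converse implications are proved in Section~\ref{sec:converse}. Section~\ref{sec:app} gives applications.

\section{Preliminaries}\label{sec:prelim}

Throughout, $G$ is a locally compact Hausdorff groupoid with unit space $X$ and left Haar system $\{\lambda^x\}_{x\in X}$. We write $\lambda_x$ for the image of $\lambda^x$ under inversion. \'{E}tale groupoids carry their counting measures. The conjugate exponent of $p\in[1,\infty]$ is $q$, and $t^0=1$ for all $t\geq0$.

\subsection{Banach algebras associated with groupoids}

For $f,g\in C_c(G)$, put $\check f(\gamma)=f(\gamma^{-1})$ and
\[
(f*g)(\gamma)=\int f(\eta)g(\eta^{-1}\gamma)\,d\lambda^{r(\gamma)}(\eta),
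\]
\[
Rf(x)=\int f\,d\lambda^x,\qquad Sf(x)=\int f\,d\lambda_x .
\]
For a continuous function $u$ on $X$, we write $uf=(u\circ r)f$ and $fu=(u\circ s)f$. Then $(f*g)^\vee=\check g*\check f$, and
\begin{equation}\label{eq:RS}
(fu)*g=f*(ug),\quad R(f*g)=R\bigl(f(Rg)\bigr),\quad S(f*g)=S\bigl((Sf)g\bigr).
\end{equation}
Set
\[
\|f\|_{I,r}=\|R|f|\|_\infty,\quad \|f\|_{I,s}=\|S|f|\|_\infty,\quad \|f\|_I=\max\{\|f\|_{I,r},\|f\|_{I,s}\}.
\]
The completions of $C_c(G)$ in $\|\cdot\|_{I,r}$ and $\|\cdot\|_I$ are $L^1(G)$ and $F_I(G)$.

For $1<p<\infty$, let $\|f\|_{p,\red}$ be the supremum over $x\in X$ of the norm of the integral operator on $L^p(G_x,\lambda_x)$ with kernel $f(\gamma\eta^{-1})$. At the endpoints, put $\|f\|_{1,\red}=\|f\|_{I,s}$ and $\|f\|_{\infty,\red}=\|f\|_{I,r}$. The completion in $\|\cdot\|_{p,\red}$ is $F^p_{\red}(G)$. Thus $F^\infty_{\red}(G)=L^1(G)$, and $f\mapsto\check f$ is an isometric anti-isomorphism of this algebra onto $F^1_{\red}(G)$.

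H\"older's inequality gives the Schur test: for $\alpha,\beta\in C_c(G)_+$,
\begin{equation}\label{eq:schur}
|f|\leq\alpha^{1/q}\beta^{1/p}\quad\Longrightarrow\quad
\|f\|_{p,\red}\leq\|\alpha\|_{I,r}^{1/q}\,\|\beta\|_{I,s}^{1/p}.
\end{equation}
In particular $\|f\|_{p,\red}\leq\|f\|_I$. For \'{e}tale $G$, the full algebra $F^p(G)$ is the completion of $C_c(G)$ in a norm lying between these two \cite{BKM}. We need nothing else about it.

\begin{lem}\label{lem:cutoff}
Let $C\subseteq V\subseteq G$, with $C$ compact and $V$ open. There is $\kappa\in C_c(V)_+$ such that $R\kappa\leq1$, with equality on $r(C)$.
\end{lem}

\begin{proof}
Choose $f\in C_c(V)_+$ that is positive on $C$. There is $t>0$ with $Rf\geq t$ on $r(C)$. Take $\kappa=\max(t,Rf)^{-1}f$.
\end{proof}

\begin{defn}
Let $K\subseteq X$ be compact, let $W$ be an open neighborhood of $X$ in $G$, and let $\eps>0$. A \emph{$(K,W,\eps)$-unit} is a function $e\in C_c(W)_+$ such that $\check e=e$, $Re\leq1$, and $Re\geq1-\eps$ on $K$.
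\end{defn}

Such a function has $\|e\|_I\leq1$. The next lemma is standard; compare \cite{MRW} and \cite[Proposition~4.7]{CDW}.

\begin{lem}\label{lem:unit}
For every finite set $\mathcal F\subseteq C_c(G)$ and $\delta>0$, there is a triple $(K,W,\eps)$ such that every $(K,W,\eps)$-unit $e$ satisfies $\|e*f-f\|_I<\delta$ and $\|f*e-f\|_I<\delta$ for all $f\in\mathcal F$.
\end{lem}

\begin{proof}
It suffices to treat one function $f$. Since $\check e=e$, it also suffices to treat $e*f$. Let $C'$ be a compact neighborhood of $C=\supp f$, and let $\eps>0$. Consider the set of $\eta\in G$ for which some $\gamma\in C$ with $r(\gamma)=s(\eta)$ satisfies
\[
\eta\gamma\notin\operatorname{int}C'\quad\text{or}\quad|f(\eta\gamma)-f(\gamma)|\geq\eps .
\]
This set misses $X$, and it is closed because $C$ is compact. Let $W$ be a symmetric open neighborhood of $X$ that misses it. If $e$ is an $(r(C),W,\eps)$-unit, then $e*f-f$ vanishes off $C'$ and is bounded by $\eps(1+\|f\|_\infty)$. Now take $\eps$ small.
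\end{proof}

\subsection{Amenability}

For $\xi\in C_c(G)$ and $\omega\in G$, put
\[
\Delta_\xi(\omega)=\int|\xi(\omega^{-1}\gamma)-\xi(\gamma)|\,d\lambda^{r(\omega)}(\gamma).
\]

\begin{defn}[cf.\ {\cite[Proposition~2.2.13]{ADR}}]\label{def:amen}
The groupoid $G$ is \emph{amenable} if, for every compact $C\subseteq G$ and $\eps>0$, there is $\xi\in C_c(G)_+$ such that $R\xi\leq1$, $R\xi=1$ on $r(C)\cup s(C)$, and $\Delta_\xi\leq\eps$ on $C$.
\end{defn}

\begin{rem}\label{rem:normalize}
It is enough to find, for every $C$ and $\eps$, a complex-valued $\zeta\in C_c(G)$ with $|R\zeta|\geq\frac12$ on $r(C)\cup s(C)$ and $\Delta_\zeta\leq\eps$ on $C$. Indeed, $\xi=\max(\frac12,R|\zeta|)^{-1}|\zeta|$ then satisfies Definition~\ref{def:amen} with $4\eps$ in place of $\eps$. This follows from the inequality $\bigl\|v/\|v\|-w/\|w\|\bigr\|\leq2\|v-w\|/\|v\|$, valid in any normed space.
\end{rem}

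For a Banach algebra $A$, let $\mu\colon A\pten A\to A$ be multiplication on the projective tensor product. By \cite{Joh2}, $A$ is amenable if and only if it has a \emph{bounded approximate diagonal}. This is a bounded net $(m_\nu)$ in $A\pten A$ such that
\[
f\cdot m_\nu-m_\nu\cdot f\to0,\qquad \mu(m_\nu)f\to f\qquad(f\in A).
\]
It suffices to check these conditions on a dense subalgebra $A_0$, and the net can always be taken in the algebraic tensor product $A_0\odot A_0$. Amenability passes along continuous homomorphisms with dense range.

\section{An estimate for projective tensor norms}\label{sec:tensor}

In Sections~\ref{sec:tensor}--\ref{sec:forward}, $A$ denotes one of the following algebras:
\begin{itemize}
\item[(P)] $A=F^p_{\red}(G)$, where $p\in[1,\infty]$;
\item[(I)] $A=F_I(G)$, where $G$ is \'{e}tale.
\end{itemize}
Unlabelled norms are those of $A$ and $A\pten A$.

\begin{defn}
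Let $\phi\in C_c(G)$ and $g\in C_b(X)_+$. In case (P), write $\phi\prec g$ if there are $\alpha,\beta\in C_c(G)_+$ with
\[
|\phi|\leq\alpha^{1/q}\beta^{1/p},\qquad R\alpha\leq g,\qquad S\beta\leq g .
\]
In case (I), write $\phi\prec g$ if $R|\phi|\leq g$ and $S|\phi|\leq g$.
\end{defn}

In both cases the relation has the following properties.
\begin{itemize}
\item[(C1)] If $\phi\prec g$ and $F\in C_b(G)$ satisfies $|F|\leq1$, then $F\phi\prec g$.
\item[(C2)] If $\phi_i\prec g_i$ for finitely many $i$, then $\sum_i\phi_i\prec\sum_ig_i$.
\item[(C3)] If $\phi\prec g$ and $u=\max(1,g)^{-1}$, then $\|u\phi u\|\leq1$.
\end{itemize}
These are immediate in case (I). In case (P), (C2) is H\"older's inequality, and (C3) is \eqref{eq:schur} applied to $u\alpha u$ and $u\beta u$.

We use the classical Grothendieck inequality in the following form; see \cite[Section~2]{Pis}. If $T$ is a bounded bilinear form on a commutative $C^*$-algebra, then for all finite families $(x_k)$ and $(y_k)$,
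\begin{equation}\label{eq:GT}
\Bigl|\sum_kT(x_k,y_k)\Bigr|\leq2\|T\|\,\Bigl\|\sum_k|x_k|^2\Bigr\|^{1/2}\Bigl\|\sum_k|y_k|^2\Bigr\|^{1/2}.
\end{equation}
The next proof truncates a random sum and absorbs the error, a device borrowed from a well-known proof of \eqref{eq:GT} itself.

\begin{prop}\label{prop:pack}
For $i$ in a finite set, let $g_i\colon X\to[0,1]$ be continuous and let $0<c_i\leq B$. Suppose that $\sum_ic_ig_i\leq B$. If $\phi_i\prec g_i$ and $\psi_i\prec g_i$ for all $i$, then
\[
\Bigl\|\sum_ic_i\,\phi_i\otimes\psi_i\Bigr\|\leq32B .
\]
\end{prop}

\begin{proof}
Let $T$ be a bilinear form on $A$ of norm at most one, and put
\[
v_i=\sup\{|T(\phi,\psi)|:\phi\prec g_i,\ \psi\prec g_i\}.
\]
By (C3), $v_i\leq1$. It suffices to prove that $\sum_ic_iv_i\leq32B$.

Form a random set $J$ by including each index $i$ independently with probability $c_i/(16B)$. Put
\[
u=\max\Bigl(1,\sum_{j\in J}g_j\Bigr)^{-1},\qquad F=(u\circ r)(u\circ s),\qquad D=1-F .
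\]
Take arbitrary $\phi_i,\psi_i\prec g_i$. For any signs $\epsilon_i$, the elements $F\sum_{i\in J}\epsilon_i\phi_i$ and $F\sum_{i\in J}\epsilon_i\psi_i$ have norm at most one, by (C1)--(C3). Averaging over the signs gives $|\sum_{i\in J}T(F\phi_i,F\psi_i)|\leq1$. Let $\E_i$ denote expectation conditional on $i\in J$. Averaging over $J$, we obtain
\begin{equation}\label{eq:trunc}
\Bigl|\sum_ic_i\,\E_iT(F\phi_i,F\psi_i)\Bigr|\leq16B .
\end{equation}

If $i\in J$, then $g_i\leq1$ gives
\[
1-u\leq\Bigl(\sum_{j\in J}g_j-1\Bigr)_+\leq\sum_{j\in J\setminus\{i\}}g_j .
\]
Hence $\E_i(1-u)\leq\frac1{16}$ on $X$, and so $\E_iD^2\leq\E_iD\leq\frac18$ on $G$.

By (C1), the bilinear form $T_i(F_1,F_2)=T(F_1\phi_i,F_2\psi_i)$ on $C_b(G)$ has norm at most $v_i$. We have
\[
T_i(1,1)-\E_iT_i(F,F)=T_i(\E_iD,1)+T_i(1,\E_iD)-\E_iT_i(D,D).
\]
The first two terms on the right have modulus at most $v_i/8$. The third has modulus at most $v_i/4$, by \eqref{eq:GT}. Together with \eqref{eq:trunc}, this yields
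\[
\Bigl|\sum_ic_iT(\phi_i,\psi_i)\Bigr|\leq16B+\frac12\sum_ic_iv_i .
\]
The supremum of the left side over all choices of $\phi_i,\psi_i\prec g_i$ is $\sum_ic_iv_i$. The result follows.
\end{proof}

\section{Approximate identities with bounded factorizations}\label{sec:units}

Amenability is not assumed in this section. We first build partitions of unity along the range fibers whose pieces do not accumulate over any one source.

\subsection{Mass and load}

\begin{defn}
A \emph{system} is a finite family $\kappa=(\kappa_l)$ in $C_c(G)_+$. Zero members are always discarded. Its \emph{mass} and \emph{load} are the functions
\[
\mass(\kappa)=\sum_lR\kappa_l,\qquad
\load(\kappa)=\sum_l\|\kappa_l\|_{I,r}\,1_{s(\supp\kappa_l)}
\]
on $X$. Given an open cover $\cV$ of $G$, the system is \emph{$\cV$-fine} if each $\supp\kappa_l$ lies in a member of $\cV$.
\end{defn}

Mass and load are additive under disjoint unions of systems, and mass is continuous. For $a\in C_c(G)_+$, an open or compact set $U\subseteq X$, and $y\in X$, put
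\[
\|a\|_U=\sup_{x\in X}\int_{s^{-1}(U)}a\,d\lambda^x,\qquad
\atom(a)(y)=\inf\{\|a\|_U:U\ni y\text{ open}\}.
\]
Since $\|a\|_U$ increases with $U$, we have $\atom(a+b)\leq\atom(a)+\atom(b)$. By \eqref{eq:RS},
\begin{equation}\label{eq:local}
\|a*b\|_{I,r}\leq\|a\|_{r(\supp b)}\,\|b\|_{I,r}\qquad(a,b\in C_c(G)_+).
\end{equation}

\begin{lem}\label{lem:move}
Let $\cV$ be an open cover of $G$, and let $\eps>0$.
\begin{enumerate}
\item For $h\in C_c(X)_+$, there is a $\cV$-fine system with mass at least $h$ and load at most $h+\eps$.
\item For $a\in C_c(G)_+$, there is a $\cV$-fine system with mass at least $\atom(a)$ and load at most $Ra+\eps$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $C$ be a compact subset of some $V\in\cV$, let $g\in C_c(X)_+$, and let $\delta>0$. For each integer $0\leq k\leq\|g\|_\infty/\delta$, put
\[
C_k=\{\gamma\in C:g(s(\gamma))\geq k\delta\},\qquad
V_k=\{\gamma\in V:g(s(\gamma))>(k-1)\delta\}.
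\]
Lemma~\ref{lem:cutoff} gives $\kappa_k\in C_c(V_k)_+$ such that $R\kappa_k\leq\delta$, with equality on $r(C_k)$. Counting the relevant values of $k$, we see that
\begin{equation}\label{eq:move}
\load(\kappa)\leq g+2\delta,\qquad
\mass(\kappa)(r(\gamma))\geq g(s(\gamma))\quad(\gamma\in C).
\end{equation}

For (1), a partition of unity reduces us to the case in which $\supp h$ lies in a member of $\cV$. Apply \eqref{eq:move} with $C=\supp h$ and $g=h$.

For (2), subadditivity of $\atom$ lets us assume in the same way that $C=(\supp a)^{-1}$ lies in a member of $\cV$. Apply \eqref{eq:move} with $g=Ra$. Then
\[
Ra(r(\gamma))\leq\mass(\kappa)(s(\gamma))\qquad(\gamma\in\supp a).
\]
If $\int_{s^{-1}(U)}a\,d\lambda^x$ is nonzero, some $\gamma\in\supp a$ has range $x$ and source in $U$. It follows that $\|a\|_U\leq\sup_U\mass(\kappa)$. As the mass is continuous, $\atom(a)\leq\mass(\kappa)$.
\end{proof}

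\begin{prop}\label{prop:transport}
Let $a_1,\dots,a_n\in C_c(G)_+$ and $B\geq1+\|\sum_ka_k\|_{I,r}$. Put $\Lambda(U)=1+\sum_k\|a_k\|_U$. For every compact $K\subseteq X$ and every open cover $\cV$ of $G$, there is a $\cV$-fine system $\kappa$, with supports $C_l=\supp\kappa_l$, such that
\begin{enumerate}
\item $\mass(\kappa)\leq1$, with equality on $K$;
\item $\sum_l\Lambda(r(C_l))\,\|\kappa_l\|_{I,r}\,1_{s(C_l)}\leq3B$;
\item $\sum_l\|\kappa_l\|_{I,r}\,1_{r(C_l)}\leq2$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $h_*=(1+\sum_k\atom(a_k))1_K$. This function is bounded, but it may be discontinuous. We therefore work with a decreasing sequence of continuous majorants and average the resulting systems.

\emph{Step 1.} Let $h\in C_c(X)_+$ satisfy $h\geq h_*$. We construct $h'\in C_c(X)$ with $h_*\leq h'\leq h$, and a $\cV$-fine system satisfying (1) for which the left side of (2) is at most
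\begin{equation}\label{eq:step}
2B+\tfrac12+2(h-h').
\end{equation}

For $y\in K$ we have $1\leq\inf_{U\ni y}\Lambda(U)=h_*(y)\leq h(y)$, the infimum being over open sets. So $y$ has an open neighborhood $U_y$ on which $2h\geq\Lambda(U_y)$. Let $\cV'$ be the open cover of $G$ by the sets $V\cap r^{-1}(U_y)$ and $V\setminus r^{-1}(K)$, for $V\in\cV$ and $y\in K$.

Apply Lemma~\ref{lem:move}(1) to a function in $C_c(X)$ lying between $1_K$ and $1$, and Lemma~\ref{lem:move}(2) to each $a_k$. The union is a $\cV'$-fine system $w'$ with mass at least $h_*$ and load at most $B+\frac18$. Put $h'=\min(h,\mass(w'))$. Adjoin the system given by Lemma~\ref{lem:move}(1) for $h-h'$. We obtain a $\cV'$-fine system $w$ with
\[
\mass(w)\geq h,\qquad \load(w)\leq B+\tfrac14+h-h' .
\]

Set $\kappa_l=\max(1,\mass(w))^{-1}w_l$, and keep only those $l$ for which $r(C_l)$ meets $K$. Since $\mass(w)\geq1$ on $K$, condition (1) holds. Each remaining $r(C_l)$ lies in some $U_y$, and $\mass(w)\geq\Lambda(U_y)/2$ there. Hence
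\[
\Lambda(r(C_l))\,\|\kappa_l\|_{I,r}\leq2\|w_l\|_{I,r},
\]
which gives \eqref{eq:step}.

\emph{Step 2.} Choose $h_1\in C_c(X)_+$ with $h_1\geq h_*$, and a positive integer $N\geq4\|h_1\|_\infty$. Apply Step~1 repeatedly, with $h_{j+1}=h_j'$, to obtain $N$ systems. Take their union and divide each member by $N$. Condition (1) is preserved. The bounds \eqref{eq:step} telescope, so the left side of (2) is at most
\[
2B+\tfrac12+2\|h_1\|_\infty/N\leq3B .
\]

\emph{Step 3.} To arrange (3), we cut each $\kappa_l$ into $M$ layers. Put $g=R\kappa_l$ and $\delta=\|g\|_\infty/M$. For $0\leq j<M$, let $g_j=\min(\delta,(g-j\delta)_+)$ and $u_j=g_j/g$. Where $g=0$, set $u_0=1$ and $u_j=0$ for $j\geq1$. The $u_j$ form a continuous partition of unity on $X$.

Replace $\kappa_l$ by the functions $u_j\kappa_l$. Each has norm $\|u_j\kappa_l\|_{I,r}=\delta$ and support in $C_l$, so (1) and (2) persist. Also $g\geq j\delta$ on $r(\supp u_j\kappa_l)$. These $M$ functions therefore contribute at most $R\kappa_l+\|\kappa_l\|_{I,r}/M$ to the left side of (3). Summing over $l$ proves (3) for large $M$.
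\end{proof}

\subsection{The factorization theorem}

Define the \emph{insertion product} on $A\pten A$ by
\[
(a\otimes b)\bullet(\phi\otimes\psi)=(a*\phi)\otimes(\psi*b).
\]
It satisfies
\begin{equation}\label{eq:insert}
\begin{gathered}
\|m\bullet d\|\leq\|m\|\|d\|,\\
f\cdot(m\bullet d)=(f\cdot m)\bullet d,\qquad (m\bullet d)\cdot f=(m\cdot f)\bullet d .
\end{gathered}
\end{equation}

The tensor $d$ below is a quantitative version of the sum of pairings in \cite[Proposition~4.8]{CDW}, for $G$ regarded as a $(G,G)$-equivalence. The normalization by source integrals goes back to \cite{MRW}.

\begin{thm}\label{thm:factor}
Let $a_k,b_k\in C_c(G)_+$, for $1\leq k\leq n$, satisfy $\|\sum_ka_k*b_k\|_I<1$. In case \textup{(I)}, assume that each $a_k$ and each $b_k$ is supported in an open bisection. For every triple $(K,W,\eps)$, there is $d\in C_c(G)\odot C_c(G)$ such that
\begin{enumerate}
\item $\mu(d)$ is a $(K,W,\eps)$-unit;
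\item $\|d\|\leq544$;
\item $\bigl\|(\sum_kz_k\,a_k\otimes b_k)\bullet d\bigr\|\leq544$ for all scalars $z_k$ with $|z_k|\leq1$.
\end{enumerate}
\end{thm}

\begin{proof}
For $\delta>0$, put
\[
a_k'=a_k(Rb_k+2\delta),\qquad b_k'=\check b_k(Sa_k+2\delta).
\]
By \eqref{eq:RS} and the hypothesis, we can fix $\delta$ so small that
\begin{equation}\label{eq:delta}
\begin{gathered}
\sum_kRa_k'\leq1,\qquad\sum_kRb_k'\leq1,\\
(Sa_k+2\delta)(Rb_k+2\delta)\leq(Sa_k)(Rb_k)+\tfrac1n .
\end{gathered}
\end{equation}

Let $\cV$ be a cover of $G$ by open sets $V$ such that $VV^{-1}\subseteq W$, and such that all the functions $Sa_k$ and $Rb_k$ oscillate by at most $\delta$ on $r(V)$. In case (I), take these sets to be bisections. Apply Proposition~\ref{prop:transport} to the $2n$ functions $a_k',b_k'$, with $B=3$. For the resulting system $\kappa$, write $c_l=\|\kappa_l\|_{I,r}$ and $U_l=r(C_l)$. Then
\begin{equation}\label{eq:nine}
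\sum_l\Bigl(1+\sum_k\bigl(\|a_k'\|_{U_l}+\|b_k'\|_{U_l}\bigr)\Bigr)c_l\,1_{s(C_l)}\leq9 .
\end{equation}
Put $\tau_{kl}=\delta+\max_{U_l}Sa_k$ and $\rho_{kl}=\delta+\max_{U_l}Rb_k$. These numbers are positive, and on $U_l$ we have
\begin{equation}\label{eq:osc}
Sa_k\leq\tau_{kl}\leq Sa_k+2\delta,\qquad Rb_k\leq\rho_{kl}\leq Rb_k+2\delta .
\end{equation}

For $t>0$, let $\sigma_l=S\kappa_l+t$ and $\chi_l=(S\kappa_l)/\sigma_l$. The function $\chi_l$ is continuous and $\chi_l\leq1_{s(C_l)}$. Define
\[
d=\sum_ld_l,\qquad d_l=\kappa_l\sigma_l^{-1/p}\otimes\sigma_l^{-1/q}\check\kappa_l,
\]
where in case (I) we take $p=q=2$.

The function $e=\mu(d)=\sum_l(\kappa_l\sigma_l^{-1})*\check\kappa_l$ is nonnegative, is supported in $W$, and satisfies $\check e=e$. Moreover $Re=\sum_lR(\kappa_l\chi_l)\leq1$. If $\kappa_l(\gamma)>0$, then $S\kappa_l(s(\gamma))>0$. Hence $\kappa_l\chi_l$ increases to $\kappa_l$ as $t\downarrow0$, uniformly by Dini's theorem. We fix $t$ so small that $Re\geq1-\eps$ on $K$. This proves (1).

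\emph{Case \textup{(P)}.} With $\alpha=\kappa_l/c_l$ and $\beta=\kappa_l\sigma_l^{-1}$, we have
\[
d_l=c_l\,\alpha^{1/q}\beta^{1/p}\otimes\check\beta^{1/q}\check\alpha^{1/p}.
\]
Both tensor factors are $\prec g_l$, where $g_l=\max(R\kappa_l/c_l,\chi_l)\leq1$. By \eqref{eq:nine}, $c_l\leq9$ and $\sum_lc_lg_l\leq10$. Proposition~\ref{prop:pack} gives $\|d\|\leq320$.

For (3), put $c_{kl}=(\|a_k'\|_{U_l}+\|b_k'\|_{U_l})c_l$, so that $c_{kl}\leq9$. By \eqref{eq:osc} and \eqref{eq:local},
\begin{equation}\label{eq:outer}
\begin{aligned}
\rho_{kl}\,R(a_k*\kappa_l)&\leq R(a_k'*\kappa_l)\leq c_{kl},\\
\tau_{kl}\,S(\check\kappa_l*b_k)&\leq R(b_k'*\kappa_l)\leq c_{kl}.
\end{aligned}
\end{equation}
If $c_{kl}=0$, then $(a_k\otimes b_k)\bullet d_l=0$, and we omit this pair of indices. Otherwise define
\begin{align*}
\alpha&=\frac{\rho_{kl}}{c_{kl}}\,a_k*\kappa_l,&
\beta&=\frac1{\tau_{kl}}\,(a_k*\kappa_l)\sigma_l^{-1},\\
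\alpha'&=\frac1{\rho_{kl}}\,\sigma_l^{-1}(\check\kappa_l*b_k),&
\beta'&=\frac{\tau_{kl}}{c_{kl}}\,\check\kappa_l*b_k .
\end{align*}
The powers of $\rho_{kl}$ and $\tau_{kl}$ cancel, and we get
\[
(a_k\otimes b_k)\bullet d_l=c_{kl}\,\alpha^{1/q}\beta^{1/p}\otimes(\alpha')^{1/q}(\beta')^{1/p}.
\]
By \eqref{eq:RS} and \eqref{eq:osc}, $S\beta\leq\chi_l$ and $R\alpha'\leq\chi_l$. Thus both tensor factors are $\prec g_{kl}$, where $g_{kl}=\max(R\alpha,S\beta',\chi_l)$. By \eqref{eq:outer}, $g_{kl}\leq1$. Using $\mass(\kappa)\leq1$, \eqref{eq:delta} and \eqref{eq:nine}, we find
\[
\sum_{k,l}c_{kl}g_{kl}\leq\sum_kRa_k'+\sum_kRb_k'+9\leq11 .
\]
The scalars $z_k$ are absorbed by (C1). Proposition~\ref{prop:pack} proves (3), with constant $352$.

\emph{Case \textup{(I)}.} Finitely many compact subsets of $X$ have open neighborhoods with the same pattern of empty intersections. By Urysohn's lemma, Proposition~\ref{prop:pack} therefore remains true in this case when the $g_i$ are indicator functions of compact sets.

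Now $c_l=\|\kappa_l\|_\infty$, and $\kappa_l\sigma_l^{-1/2}\leq c_l^{1/2}$. So $d_l=c_l\,\phi\otimes\check\phi$, where $|\phi|\leq1$ and $\phi$ is supported in the bisection $C_l$. Take $g_l=1_{r(C_l)\cup s(C_l)}$. By Proposition~\ref{prop:transport}(3) and \eqref{eq:nine}, $\sum_lc_lg_l\leq11$. Hence $\|d\|\leq352$.

For (3), put $c_{kl}=\tau_{kl}\rho_{kl}c_l$. Then $(a_k\otimes b_k)\bullet d_l=c_{kl}\,\phi\otimes\psi$, where $|\phi|,|\psi|\leq1$ and the supports lie in the compact bisections $(\supp a_k)C_l$ and $C_l^{-1}(\supp b_k)$. Let $E_{kl}$ be the range of the first bisection and $E_{kl}'$ the source of the second. Let $g_{kl}$ be the indicator function of $E_{kl}\cup s(C_l)\cup E_{kl}'$.

For $y\in U_l$, \eqref{eq:delta} and \eqref{eq:osc} give
\begin{equation}\label{eq:etale}
\tau_{kl}\rho_{kl}\leq Sa_k(y)Rb_k(y)+\tfrac1n\leq\|a_k'\|_{U_l}+\tfrac1n .
\end{equation}
Hence $\sum_{k,l}c_{kl}1_{s(C_l)}\leq9$ by \eqref{eq:nine}.

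Fix $k$ and $x\in r(\supp a_k)$. Let $y$ be the source of the unique arrow of $\supp a_k$ with range $x$. Then $x\in E_{kl}$ if and only if $y\in U_l$. Also $Sa_k(y)Rb_k(y)=R(a_k*b_k)(x)$. By \eqref{eq:etale} and Proposition~\ref{prop:transport}(3),
\[
\sum_lc_{kl}1_{E_{kl}}(x)\leq2\bigl(R(a_k*b_k)(x)+\tfrac1n\bigr).
\]
Thus $\sum_{k,l}c_{kl}1_{E_{kl}}\leq4$. By symmetry, the same bound holds for the sets $E_{kl}'$. Altogether $\sum_{k,l}c_{kl}g_{kl}\leq17$, and Proposition~\ref{prop:pack} gives the constant $32\cdot17=544$.
\end{proof}

\section{Approximate diagonals}\label{sec:forward}

We regard $C_c(G)\odot C_c(G)$ as a subspace of $C_c(G\times G)$. The left and right actions of $C_c(G)$ extend to the larger space, by convolution in the first and second variable respectively. Multiplication extends by
\[
\mu(N)(\omega)=\int N(\gamma,\gamma^{-1}\omega)\,d\lambda^{r(\omega)}(\gamma).
\]
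Define a seminorm on $C_c(G\times G)$ by
\[
[N]=\bigl\|\mu(|N|)\bigr\|_I .
\]
We have $\|\mu(N)\|_I\leq[N]$, and both $[f\cdot N]$ and $[N\cdot f]$ are at most $\|f\|_I[N]$. If $N$ is supported in $C\times C$ and $w\in C_c(G)_+$ equals $1$ on $C$, then $[N]\leq\|N\|_\infty\|w\|_I^2$. So the seminorm is continuous for uniform convergence with supports in a fixed compact set.

Amenability readily gives an approximate diagonal for this seminorm, by the formula familiar from group algebras.

\begin{lem}\label{lem:weak}
Suppose that $G$ is amenable. For every finite set $\mathcal F\subseteq C_c(G)$ and $\delta>0$, there is $m\in C_c(G)\odot C_c(G)$ such that
\[
[m]<1+\delta,\qquad[f\cdot m-m\cdot f]<\delta,\qquad\|\mu(m)*f-f\|_I<\delta\qquad(f\in\mathcal F).
\]
\end{lem}

\begin{proof}
Let $\xi$ be as in Definition~\ref{def:amen}, for a compact set containing the supports of all $f\in\mathcal F$. Let $e$ be a $(K,W,\eps)$-unit; these exist by Theorem~\ref{thm:factor}. By Tietze's theorem, there is $M\in C_c(G\times G)$ such that
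\[
M(\gamma,\eta)=\xi(\gamma)e(\gamma\eta)\qquad\text{whenever }s(\gamma)=r(\eta).
\]
Then $\mu(|M|)=\mu(M)=(R\xi)e$. Hence $[M]\leq1$. Since $(R\xi)f=f$ for $f\in\mathcal F$, we also have $\|\mu(M)*f-f\|_I\leq\|e*f-f\|_I$.

If $r(\gamma)=r(\omega)$, the value of $f\cdot M-M\cdot f$ at $(\gamma,\gamma^{-1}\omega)$ is
\[
\int f(\eta)\bigl(\xi(\eta^{-1}\gamma)-\xi(\gamma)\bigr)e(\eta^{-1}\omega)\,d\lambda^{r(\omega)}(\eta)
+\xi(\gamma)(f*e-e*f)(\omega).
\]
Taking absolute values and integrating in $\gamma$, we get
\[
\mu(|f\cdot M-M\cdot f|)\leq(|f|\Delta_\xi)*e+|f*e-e*f| .
\]
Therefore
\[
[f\cdot M-M\cdot f]\leq\|f\|_I\sup_{\supp f}\Delta_\xi+\|f*e-e*f\|_I .
\]
By amenability and Lemma~\ref{lem:unit}, we can choose $\xi$ and $e$ so that $M$ satisfies the three required strict inequalities. Finally, approximate $M$ uniformly by algebraic tensors with supports in a fixed compact set.
\end{proof}

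\begin{thm}\label{thm:forward}
Let $G$ be amenable. Then $F^p_{\red}(G)$ is amenable for every $p\in[1,\infty]$. If $G$ is also \'{e}tale, then $F_I(G)$ is amenable. In each case there is an approximate diagonal bounded by $1089$.
\end{thm}

\begin{proof}
Fix a finite set $\mathcal F\subseteq C_c(G)$ and $\eps>0$. Given $m\in C_c(G)\odot C_c(G)$, let $n_0=m$, and let $n_1,\dots,n_J$ be the tensors $\eps^{-1}(f\cdot m-m\cdot f)$ for $f\in\mathcal F$. Put $N=\sum_{k=0}^J|n_k|$. By Lemma~\ref{lem:weak}, we can choose $m$ so that
\[
[N]<2,\qquad\|\mu(m)*f-f\|_I<\eps\quad(f\in\mathcal F).
\]

We first express the $n_k$, up to a small error, in terms of positive elementary tensors. Write each $n_k$ as a finite sum of elementary tensors. The finitely many functions involved are supported in a compact set $C$; fix a compact neighborhood $C'$ of $C$. Given $\delta>0$, choose finitely many nonzero $\theta_i\in C_c(G)_+$, supported in $C'$, such that
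\begin{itemize}
\item $\sum_i\theta_i\leq1$, with equality on $C$;
\item each of the functions involved oscillates by at most $\delta$ on each $\supp\theta_i$;
\item in case (I), each $\theta_i$ is supported in an open bisection.
\end{itemize}
Pick $\gamma_i\in\supp\theta_i$, and put
\[
n_k'=\sum_{i,j}n_k(\gamma_i,\gamma_j)\,\theta_i\otimes\theta_j,\qquad
N'=\sum_{i,j}N(\gamma_i,\gamma_j)\,\theta_i\otimes\theta_j .
\]
The tensor $n_k'$ arises from $n_k$ by replacing each factor $a$ with $\sum_ia(\gamma_i)\theta_i$. This changes $a$ by at most $\delta$, and only on $C'$. So $n_k'\to n_k$ in $A\pten A$ as $\delta\to0$. Also $N'\to N$ uniformly, with supports in $C'\times C'$. Fix $\delta$ so that
\[
\|n_k-n_k'\|\leq\tfrac1{544}\quad(0\leq k\leq J),\qquad[N']<2 .
\]

The functions $a_{ij}=\frac12N(\gamma_i,\gamma_j)\theta_i$ and $b_{ij}=\theta_j$ satisfy the hypothesis of Theorem~\ref{thm:factor}, since $\|\sum_{i,j}a_{ij}*b_{ij}\|_I=\frac12[N']$. Each $n_k'$ has the form $2\sum_{i,j}z_{ij}\,a_{ij}\otimes b_{ij}$ with $|z_{ij}|\leq1$. For any triple $(K,W,\eps')$, that theorem gives a tensor $d$ such that $e=\mu(d)$ is a $(K,W,\eps')$-unit and
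\[
\|n_k\bullet d\|\leq\|n_k'\bullet d\|+\|n_k-n_k'\|\|d\|\leq1089\qquad(0\leq k\leq J).
\]

Put $\widetilde m=m\bullet d$. By \eqref{eq:insert},
\[
\|\widetilde m\|\leq1089,\qquad\|f\cdot\widetilde m-\widetilde m\cdot f\|\leq1089\,\eps\quad(f\in\mathcal F).
\]
If $m=\sum_i\phi_i\otimes\psi_i$, then $\mu(\widetilde m)=\sum_i\phi_i*e*\psi_i$. By Lemma~\ref{lem:unit}, a suitable choice of $(K,W,\eps')$ makes this so close to $\mu(m)$ that $\|\mu(\widetilde m)*f-f\|_I<\eps$ for all $f\in\mathcal F$. The tensors $\widetilde m$, indexed by the pairs $(\mathcal F,\eps)$, form the required approximate diagonal.
\end{proof}

\begin{rem}
The assertion about $F_I(G)$ fails without the \'{e}tale hypothesis. If $G$ is a group with modular function $\delta_G$, then $F_I(G)$ is isomorphic to the Beurling algebra with weight $w=\max(1,\delta_G^{-1})$. By \cite{Gro}, this algebra is amenable if and only if $G$ is amenable and $w(g)w(g^{-1})$ is bounded. The latter condition forces $G$ to be unimodular, so the $ax+b$ group is a counterexample.
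\end{rem}

\section{Recovering amenability of the groupoid}\label{sec:converse}

\subsection{The $L^1$-algebra}

\begin{thm}\label{thm:L1}
The groupoid $G$ is amenable if and only if $L^1(G)$ is amenable.
\end{thm}

\begin{proof}
One implication is the case $p=\infty$ of Theorem~\ref{thm:forward}. For the other, let $(m_\nu)$ be an approximate diagonal for $L^1(G)$ that lies in $C_c(G)\odot C_c(G)$ and is bounded by $M$.

The formula $\Phi(a\otimes b)=a(Rb)$ defines a contraction from $L^1(G)\pten L^1(G)$ to $L^1(G)$. By \eqref{eq:RS}, we have $\Phi(f\cdot m)=f*\Phi(m)$ and $R\Phi(m)=R\mu(m)$. Also $\Phi(m\cdot f)=0$ whenever $Rf=0$. So the functions $\xi_\nu=\Phi(m_\nu)$ satisfy $\|\xi_\nu\|_{I,r}\leq M$, and for $f\in C_c(G)$,
\begin{equation}\label{eq:kill}
R(f*\xi_\nu)\to Rf\ \text{ uniformly},\qquad
\|f*\xi_\nu\|_{I,r}\to0\ \text{ if }Rf=0 .
\end{equation}

Let $C\subseteq G$ be compact. Choose $c\in C_c(G)_+$ with $Rc=1$ on $r(C)\cup s(C)$, and put $\zeta_\nu=c*\xi_\nu$. Then $R\zeta_\nu\to1$ uniformly on $r(C)\cup s(C)$. For $\omega\in C$ and any $f\in C_c(G)$, invariance of the Haar system gives
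\begin{equation}\label{eq:compare}
\Delta_{\zeta_\nu}(\omega)\leq M\int|c(\omega^{-1}\eta)-c(\eta)-f(\eta)|\,d\lambda^{r(\omega)}(\eta)+\|f*\xi_\nu\|_{I,r}.
\end{equation}

Fix $\omega_0\in C$. The function $c(\omega_0^{-1}\,\cdot\,)-c$ on $G^{r(\omega_0)}$ has integral zero. Extend it to some $f_0\in C_c(G)$. Choose $c_0\in C_c(G)$ with $Rc_0=1$ on $r(\supp f_0)$, and put $f=f_0-(Rf_0)c_0$. Then $f$ is another extension, and $Rf=0$.

For this $f$, the integral in \eqref{eq:compare} is continuous in $\omega$ and vanishes at $\omega_0$. It is thus less than a given $\eps$ on a neighborhood of $\omega_0$. Covering $C$ by finitely many such neighborhoods and using \eqref{eq:kill}, we get $\limsup_\nu\sup_C\Delta_{\zeta_\nu}\leq M\eps$. Hence $G$ is amenable by Remark~\ref{rem:normalize}.
\end{proof}

\subsection{The linking groupoid and the reduced algebras}

For $1<p<\infty$, the map $R$ need not be bounded on $F^p_{\red}(G)$. We replace $\Phi$ by a map that multiplies a row by a column, working in an off-diagonal corner of a linking groupoid as in \cite[Section~3]{CDW}.

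\begin{thm}\label{thm:link}
Suppose that $G$ is \'{e}tale, or that $G$ is second countable and equivalent to a second-countable Hausdorff \'{e}tale groupoid. If $F^p_{\red}(G)$ is amenable for some $p\in[1,\infty]$, then $G$ is amenable.
\end{thm}

\begin{proof}
The cases $p=1,\infty$ follow from Theorem~\ref{thm:L1}, so let $1<p<\infty$. Let $(m_\nu)$ be a bounded approximate diagonal for $A=F^p_{\red}(G)$ lying in $C_c(G)\odot C_c(G)$.

Let $Z$ be a $(G,H)$-equivalence, where $H$ is \'{e}tale with unit space $Y$. The linking groupoid
\[
L=G\sqcup Z\sqcup Z^{-1}\sqcup H
\]
has unit space $X\sqcup Y$, and $Z$ is the set of arrows from $Y$ to $X$. It has a Haar system that restricts to those of $G$ and $H$ \cite[Lemma~2.2]{SW}. If $G$ is itself \'{e}tale, we take $H=G$ and let $L$ be the product of $G$ with the pair groupoid on two points. Below, $*$, $R$ and $\Delta$ refer to $L$.

For $\psi\in C_c(Z^{-1})$ and $\phi\in C_c(Z)$, define $\Psi_{\psi,\phi}\colon C_c(G)\odot C_c(G)\to C_c(Z^{-1})$ by
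\[
\Psi_{\psi,\phi}(a\otimes b)(\gamma)=(\psi*a)(\gamma)\,(b*\phi)(\gamma^{-1}).
\]
Let $y\in Y$ and $Z_y=Z\cap s^{-1}(y)$. For $z\in Z_y$, right translation by $z$ is a measure-preserving bijection $G_{r(z)}\to Z_y$. So, as in \cite[Theorem~3.3]{CDW}, left convolution by $b$ has norm at most $\|b\|$ on $L^p(Z_y)$. By duality, left convolution by $\check a$ has norm at most $\|a\|$ on $L^q(Z_y)$. H\"older's inequality now gives a constant $M_{\psi,\phi}$ such that
\begin{equation}\label{eq:Psi}
\|\Psi_{\psi,\phi}(m)\|_{I,r}\leq M_{\psi,\phi}\|m\|,\qquad
\sup_{y\in Y}|(\psi*a*\phi)(y)|\leq M_{\psi,\phi}\|a\| .
\end{equation}
Moreover, $R\Psi_{\psi,\phi}(m)(y)=(\psi*\mu(m)*\phi)(y)$ for $y\in Y$.

Fix a compact set $C\subseteq G$. As $r\colon Z\to X$ is open and surjective, Lemma~\ref{lem:cutoff} gives $c\in C_c(Z)_+$ with $Rc=1$ on $r(C)\cup s(C)$. Put $D=\supp c$. Cover the compact set $D^{-1}CD\subseteq H$ by finitely many compact sets $E_i$, each contained in an open bisection. Choose $f_i\in C_c(H)$ supported in that bisection and equal to $1$ on $E_i$. Let $K\subseteq Y$ be a compact set containing $s(D)$ and all the sets $r(\supp f_i)$ and $s(\supp f_i)$.

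We need a pairing-valued local unit for $K$. Since $Y$ is open in $H$, each $z\in Z$ has an open neighborhood $V\subseteq Z$ with $V^{-1}V\subseteq Y$. If $\phi\in C_c(V)_+$ and $\phi(z)>0$, then $\check\phi*\phi$ lies in $C_c(Y)_+$ and is positive at $s(z)$. Summing finitely many such functions and normalizing, we obtain $\psi_j\in C_c(Z^{-1})$ and $\phi_j\in C_c(Z)$ such that
\[
u=\sum_j\psi_j*\phi_j\in C_c(Y),\qquad u=1\text{ on }K .
\]
Put $\xi_\nu=\sum_j\Psi_{\psi_j,\phi_j}(m_\nu)$. For $y\in K$ we have $u(y)=1$, so
\[
R\xi_\nu(y)=\sum_{j,k}\bigl(\psi_j*\mu(m_\nu)*(\phi_j*\psi_k)*\phi_k\bigr)(y).
\]
Each $\phi_j*\psi_k$ lies in $C_c(G)$. By \eqref{eq:Psi}, $R\xi_\nu\to u^2=1$ uniformly on $K$.

Next fix $i$, write $f=f_i$, and put $a_{kj}=\phi_k*f*\psi_j\in C_c(G)$. Since $u*f=f=f*u$,
\[
f*\psi_j=\sum_k\psi_k*a_{kj},\qquad\sum_ja_{kj}*\phi_j=\phi_k*f .
\]
Let $\eta\in E_i$, and let $\gamma\in Z^{-1}$ have range $r(\eta)$. The function $f*\check f$ is supported in $Y$ and equals $1$ at $r(\eta)$. Hence
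\begin{align*}
\xi_\nu(\eta^{-1}\gamma)&=\sum_j\Psi_{f*\psi_j,\,\phi_j*\check f}(m_\nu)(\gamma)
=\sum_{j,k}\Psi_{\psi_k,\,\phi_j*\check f}(a_{kj}\cdot m_\nu)(\gamma),\\
\xi_\nu(\gamma)&=\sum_k\Psi_{\psi_k,\,\phi_k*f*\check f}(m_\nu)(\gamma)
=\sum_{j,k}\Psi_{\psi_k,\,\phi_j*\check f}(m_\nu\cdot a_{kj})(\gamma).
\end{align*}
Subtracting and using \eqref{eq:Psi}, we see that $\Delta_{\xi_\nu}\to0$ uniformly on $E_i$. It therefore does so on $D^{-1}CD$.

Finally, put $\zeta_\nu=c*\xi_\nu\in C_c(G)$. Since $s(D)\subseteq K$, we have $R\zeta_\nu\to1$ uniformly on $r(C)\cup s(C)$. For $\omega\in C$, the function $c$ has integral one over both $r(\omega)$ and $s(\omega)$, so
\[
\Delta_{\zeta_\nu}(\omega)\leq\iint c(z)c(z')\,\Delta_{\xi_\nu}(z^{-1}\omega z')\,d\lambda^{r(\omega)}(z)\,d\lambda^{s(\omega)}(z')
\leq\sup_{D^{-1}CD}\Delta_{\xi_\nu}.
\]
The right side tends to zero, and Remark~\ref{rem:normalize} shows that $G$ is amenable.
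\end{proof}

\begin{cor}\label{cor:etale}
Let $G$ be a locally compact Hausdorff \'{e}tale groupoid, and let $p\in[1,\infty]$. The following are equivalent:
\begin{enumerate}
\item $G$ is amenable;
\item $F_I(G)$ is amenable;
\item $F^p(G)$ is amenable;
\item $F^p_{\red}(G)$ is amenable.
\end{enumerate}
\end{cor}

\begin{proof}
Theorem~\ref{thm:forward} gives (1)$\Rightarrow$(2). The homomorphisms $F_I(G)\to F^p(G)\to F^p_{\red}(G)$ are contractive with dense range, so (2)$\Rightarrow$(3)$\Rightarrow$(4). Theorem~\ref{thm:link} gives (4)$\Rightarrow$(1).
\end{proof}

\begin{rem}
Some hypothesis on $G$ is necessary in Theorem~\ref{thm:link}, because the reduced $C^*$-algebra of $\mathrm{SL}_2(\mathbb R)$ is nuclear and hence amenable. We make no claim about the converse of Theorem~\ref{thm:forward} for general groupoids when $1<p<\infty$ and $p\neq2$. We have also not treated the non-Hausdorff groupoids allowed in \cite{CDW}.
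\end{rem}

\section{Applications}\label{sec:app}

\subsection{Transformation groupoids}

Let a locally compact group $\Gamma$ act on a locally compact Hausdorff space $X$. The action is called amenable if the transformation groupoid $X\rtimes\Gamma$ is amenable. The algebra $L^1(X\rtimes\Gamma)$ is $C_0(X,L^1(\Gamma))$, with the product
\[
(a*b)(x,g)=\int_\Gamma a(x,h)\,b(h^{-1}x,h^{-1}g)\,dh .
\]
For discrete $\Gamma$ and $p\in[1,\infty)$, the full and reduced $L^p$-operator algebras of $X\rtimes\Gamma$ are the corresponding $L^p$ crossed products; see \cite[Section~8.1]{CDW} and the references there. Theorem~\ref{thm:L1} and Corollary~\ref{cor:etale} give the following result.

\begin{cor}
The action of $\Gamma$ on $X$ is amenable if and only if $C_0(X,L^1(\Gamma))$, with the product above, is an amenable Banach algebra. If $\Gamma$ is discrete and $p\in[1,\infty)$, this is also equivalent to amenability of $F^p(\Gamma,C_0(X))$, and to amenability of $F^p_{\red}(\Gamma,C_0(X))$.
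\end{cor}

When $X$ is a point, the first assertion is Johnson's theorem. The second shows, for example, that the $L^p$ crossed products for the boundary action of a finitely generated free group are amenable.

\subsection{Coarse groupoids}

Let $M$ be a uniformly locally finite metric space. Its coarse groupoid $G(M)$ is Hausdorff and \'{e}tale, and it is amenable if and only if $M$ has property~A \cite[Theorem~5.3]{STY}. The $\ell^p$ uniform Roe algebra $B^p_u(M)$ is isometrically isomorphic to $F^p_{\red}(G(M))$ \cite[Proposition~5.1]{CD}. Corollary~\ref{cor:etale} applies because it does not require second countability.

\begin{cor}
Let $p\in[1,\infty)$. A uniformly locally finite metric space $M$ has property~A if and only if $B^p_u(M)$ is an amenable Banach algebra.
\end{cor}

For countable groups, property~A is equivalent to exactness \cite{Oza}. Exactness is therefore characterized by amenability of any one of the $\ell^p$ uniform Roe algebras of the group. Approximation properties of these algebras as $p$-operator spaces are studied in \cite{Chu}.

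\subsection{Equivalent groupoids}

Amenability of second-countable groupoids is invariant under equivalence \cite[Theorem~2.2.17]{ADR}. Combining this with Theorems~\ref{thm:forward}, \ref{thm:L1} and~\ref{thm:link}, we obtain the following complement to the equivalence theorem of \cite{CDW}.

\begin{cor}
Let $G$ and $H$ be equivalent second-countable, locally compact Hausdorff groupoids with Haar systems. Then $L^1(G)$ is amenable if and only if $L^1(H)$ is. If $H$ is \'{e}tale and $p_1,p_2\in[1,\infty]$, then $F^{p_1}_{\red}(G)$ is amenable if and only if $F^{p_2}_{\red}(H)$ is.
\end{cor}

The second statement applies in particular to a Hausdorff holonomy groupoid of a foliation and its reduction to a complete transversal.

\end{document}
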